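\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\rr{{\mathfrak r}}
\def\dZ{{\dot Z}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\si{{\sigma}}
\def\al{{\alpha}}
\def\la{{\lambda}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\diver}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Energy-critical NLS with 1D confinement]{Scattering for the energy-critical nonlinear Schr\"odinger equation with a general one-dimensional confinement}
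\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing energy-critical Schr\"odinger equation in dimension $d\ge 3$, with an external potential which is a function of a single coordinate. The potential is only required to be locally integrable and bounded from below. For data of any size in the energy space, we prove global existence, unconditional uniqueness, existence of wave operators and asymptotic completeness. This is the endpoint left out by the theorems of Carles and Gallo. The solutions obey a space-time bound which depends on their energy, and not otherwise on the potential.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the global dynamics of the energy-critical equation
\begin{equation}\label{eq:nls}
i\d_t u+\frac12\Delta u=V(x)u+|u|^{2\si}u,\qquad \si=\frac2{d-2},
\end{equation}
where $(t,x,y)\in\R\times\R\times\R^{d-1}$, $d\ge3$, and $\Delta=\d_x^2+\Delta_y$. Our only hypothesis on the potential is the following.

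\begin{hyp}\label{hyp:V}
The function $V\in L^1_{\rm loc}(\R)$ is real-valued, and $V+C_0\ge0$ for some constant $C_0$.
\end{hyp}

The operators
\[
M_x=-\frac12\d_x^2+V(x)+C_0,\qquad H=-\frac12\Delta+V(x)
\]
are defined through their quadratic forms. For $V\in L^2_{\rm loc}$ bounded from below, Carles and Gallo \cite{CG} solved the Cauchy problem for energy-subcritical powers, constructed wave operators, and proved asymptotic completeness for $\frac2{d-1}<\si<\frac2{d-2}$. Their work followed \cite{ACS}, where $V(x)=x^2$, and \cite{TV16}, where $x$ varies in a circle. It relies on the embedding $H^{1/2+\eps}_x\subset L^\infty_x$, and the loss of $\eps$ derivatives cannot be afforded when $\si=\frac2{d-2}$.

For $V=0$, scattering for \eqref{eq:nls} is due to Bourgain \cite{Bo} for radial data in dimension three, and to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, Ryckman and Visan \cite{RV}, and Visan \cite{Vi} in general. Global existence is known for quadratic potentials and for a class of smooth potentials of quadratic growth \cite{KVZ,Jao1,Jao2}. On $\R^{d-1}\times\mathbb T$, scattering was proved by Zhao \cite{Zh} for $d=3,4$, and by Luo \cite{Luo} for small data in every dimension. To our knowledge, large data scattering for \eqref{eq:nls} was open even for $V(x)=x^2$; the case $d=4$ is among the problems raised in \cite{MSZZZ}.

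We prove it here for all $d\ge3$, with no condition on the growth, the regularity or the monotonicity of $V$. The function spaces are those of \cite{CG}:
\[
Z=\{f\in L^2(\R^d):\ M_x^{1/2}f,\ \nabla_yf\in L^2(\R^d)\},\qquad
\tilde Z=\{f\in Z:\ yf\in L^2(\R^d)\},
\]
with their natural norms. The energy is normalized so as to be nonnegative:
\[
E(f)=\int_{\R^d}\Big(\frac12|\nabla f|^2+(V+C_0)|f|^2+\frac1{\si+1}|f|^{2\si+2}\Big)dxdy.
\]
In the next three statements, $d\ge3$ and $V$ satisfies Assumption~\ref{hyp:V}.

\begin{theorem}[Cauchy problem]\label{theo:cauchy}
For every $u_0\in Z$, \eqref{eq:nls} has exactly one solution $u\in C(\R;Z)$ with $u(0)=u_0$. Its mass and energy are conserved, and $u\in C(\R;\tilde Z)$ if $u_0\in\tilde Z$. Moreover,
\begin{equation}\label{eq:bound}
\int_\R\int_{\R^d}|u|^{\frac{2(d+2)}{d-2}}dxdydt\le\Lambda(E(u_0)),
\end{equation}
where the nondecreasing function $\Lambda:[0,\infty)\to[0,\infty)$ depends only on $d$.
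\end{theorem}

\begin{theorem}[Existence of wave operators]\label{theo:wave}
For every $u_-\in Z$, \eqref{eq:nls} has exactly one solution $u\in C(\R;Z)$ such that
\[
\|e^{itH}u(t)-u_-\|_Z\to0\quad\text{as }t\to-\infty .
\]
If $u_-\in\tilde Z$, then $u\in C(\R;\tilde Z)$ and the convergence holds in $\tilde Z$.
\end{theorem}

\begin{theorem}[Asymptotic completeness]\label{theo:AC}
For every $u_0\in Z$, there is a unique $u_+\in Z$ such that the solution given by Theorem~\ref{theo:cauchy} satisfies
\[
\|e^{itH}u(t)-u_+\|_Z\to0\quad\text{as }t\to+\infty .
\]
If $u_0\in\tilde Z$, then $u_+\in\tilde Z$ and the convergence holds in $\tilde Z$.
\end{theorem}

In \cite{Jao1,Jao2,Zh}, a concentrated solution is compared with a solution of the equation without potential. This is not possible under Assumption~\ref{hyp:V}: a solution which concentrates far from the origin may see a nontrivial potential at its own scale. We therefore run the induction on energy of \cite{Bo,KM} over all potentials at once, which is the reason why \eqref{eq:bound} is uniform. The minimal counterexample then solves an equation with an unknown potential, and we have to exclude it directly.

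For $d\ge6$, we adapt the double Duhamel argument of Killip and Visan \cite{KV} to the variable $y$. For $d\le5$, we prove an interaction Morawetz estimate in $y$ for the high frequencies, in the spirit of \cite{CKSTT,RV,Vi}. The case $d=3$ is the delicate one, because the endpoint Strichartz estimate fails for $y\in\R^2$. There we turn the potential to our advantage. By \cite{CKSTT}, the minimal counterexample can only concentrate where the potential is not negligible, and low frequency waves are small in that region. Away from it, the three-dimensional endpoint estimate is available on short time intervals. For $d\ge4$, the results for $V=0$ are not used.

\begin{remark}
The proofs apply when $V$ is replaced by any nonnegative Radon measure on an open set $\Omega\subset\R$, with Dirichlet conditions. This includes slabs, half-spaces, repulsive delta potentials on hyperplanes, and $V(x)=c/x^2$ with $c>0$. The bound \eqref{eq:bound} does not require finite mass.
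\end{remark}

\begin{remark}
Together with \cite{CG}, Theorem~\ref{theo:AC} gives asymptotic completeness for $\frac2{d-1}<\si\le\frac2{d-2}$ under the hypothesis of that paper. The upper bound is the limit of the energy space theory: for integer $\si>\frac2{d-2}$ and $V=0$, the Cauchy problem is ill-posed in $H^1$ \cite{CCT}. We do not consider $\si\le\frac2{d-1}$, and our argument gives no explicit form for $\Lambda$.
\end{remark}

\section{Technical preliminaries}

Multiplying $u$ by $e^{-iC_0t}$, we may assume $C_0=0$. We set $z=(x,y)$ and
\[
n=d-1,\quad \al=2\si=\frac4{n-1},\quad\beta=\frac{n-1}2,\quad p=2+2\al,\quad F(u)=|u|^\al u .
\]
Thus $\dot H^1(\R^d)\subset L^{2+\al}$, and $p$ is the exponent in \eqref{eq:bound}. We write $\|\cdot\|_k$ for the norm of $L^k=L^k(\R^d)$, and $\cL^k=L^k_yL^2_x$. The smooth Littlewood--Paley operators in the variable $y$ are denoted by $P_{\le\la}$, $P_{>\la}$ and $P_\la$, and the dyadic blocks in the full variable $z$ by $\Delta_N$. Finally, $\delta_hf(x,y)=f(x,y+h)-f(x,y)$.

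\subsection{A compact class of potentials}

From now on, a \emph{potential} is a pair $(\Omega,\mu)$, where $\Omega\subset\R$ is open and $\mu\ge0$ is a Radon measure on $\Omega$. Assumption~\ref{hyp:V} corresponds to $(\R,Vdx)$. Let $M_x$ be the self-adjoint operator on $L^2(\Omega)$ associated with the closed form
\[
\mathfrak q(f)=\frac12\int|f'|^2dx+\int|f|^2d\mu,\qquad f\in H^1(\R)\cap L^2(\mu),\quad f=0\text{ on }\R\setminus\Omega,
\]
and let $H=M_x-\frac12\Delta_y$. Replacing $f$ by $(|f|-\eps)_+f/|f|$ and mollifying, we see that $C_c^\infty(\Omega)$ is a core for $\mathfrak q$.

Let $\dZ$ be the Hilbert space of those $f\in\dot H^1(\R^d)$ such that, for almost every $y$, the continuous function $f(\cdot,y)$ vanishes outside $\Omega$, and
\[
\|f\|_\dZ^2:=\frac12\|\nabla f\|_2^2+\iint|f|^2d\mu\,dy<\infty .
\]
Then $Z=\dZ\cap L^2$, and $E(f)=\|f\|^2_\dZ+\frac2{2+\al}\|f\|_{2+\al}^{2+\al}$. A cut-off at infinity shows that $Z$, and hence $\cD=C_c^\infty(\Omega\times\R^n)$, is dense in $\dZ$. So $e^{-itH}$ extends to a unitary group on $\dZ$, and $A=(M_x^{1/2},2^{-1/2}\nabla_y)$ extends to an isometry from $\dZ$ into $L^2$. For almost every $y$,
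\begin{equation}\label{eq:A}
\|Af\|_{L^2_x}^2=\frac12\|\nabla f\|_{L^2_x}^2+\int|f|^2d\mu .
\end{equation}

For $z_0=(x_0,y_0)$ and $N>0$, the \emph{symmetry} $g=(z_0,N)$ acts on functions by $gf(z)=N^{-\beta}f(z_0+z/N)$. It replaces $\Omega$ by $N(\Omega-x_0)$, and $\mu$ by $B\mapsto N^{-1}\mu(x_0+B/N)$. With this change of potential, the map $u\mapsto gu(t_0+t/N^2)$ preserves the equation, the energy and the norm of $L^p_{t,z}$.

The next lemma is a one-dimensional form of the compactness of capacitary measures, due to Dal Maso and Mosco \cite{DM}. When its conclusion holds, we say that the potentials converge.

\begin{lemma}\label{lem:pot}
Every sequence of potentials has a subsequence $(\Omega_k,\mu_k)$ for which there is a potential $(\Omega,\mu)$ with the following properties. Each $\phi\in\cD$ belongs to $\dZ_k$ for large $k$. If $\|f_k\|_{\dZ_k}$ is bounded and $f_k\rightharpoonup f$ in $\dot H^1$, then $f\in\dZ$,
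\[
\iint|f|^2d\mu\,dy\le\liminf_{k\to\infty}\iint|f_k|^2d\mu_kdy,\qquad
\langle f_k,\phi\rangle_{\dZ_k}\to\langle f,\phi\rangle_\dZ\quad(\phi\in\cD).
\]
\end{lemma}

\begin{proof}
Put $\mu_k(J)=\infty$ if $J\not\subset\Omega_k$. After extraction, $\mu_k(J)$ converges in $[0,\infty]$ for every open interval $J$ with rational endpoints. Let $\Omega$ be the union of those $J$ for which the limit is finite. After a further extraction, $\mu_k$ converges vaguely on $\Omega$ to a Radon measure $\mu$.

By Rellich's theorem and the one-dimensional Gagliardo--Nirenberg inequality, $f_k\to f$ in $L^2_y(K';C(K))$ for all compact $K\subset\R$ and $K'\subset\R^n$. This gives the convergence of the scalar products. Take a subsequence which realizes the lower limit, and along which $f_k(\cdot,y)\to f(\cdot,y)$ locally uniformly for almost every $y$. Fatou's lemma gives the inequality, and shows that $\liminf\int|f_k(\cdot,y)|^2d\mu_k<\infty$ for almost every $y$. For such $y$, if $f(x,y)\ne0$, then $|f_k(\cdot,y)|\ge c>0$ on a rational interval $J\ni x$ for large $k$. Hence $\lim\mu_k(J)<\infty$, and $x\in\Omega$.
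\end{proof}

\subsection{Strichartz estimates}

We have $e^{-itH}=e^{-itM_x}e^{it\Delta_y/2}$, and $e^{-itM_x}$ is unitary on $L^2_x$. As observed in \cite{TV12,ACS,CG}, the estimates for the free group on $\R^n$ \cite{KT} therefore carry over in Hilbert space valued form, with constants independent of the potential. Namely,
\begin{equation}\label{eq:disp}
\|e^{-itH}f\|_{\cL^r}\lesssim|t|^{-n(\frac12-\frac1r)}\|f\|_{\cL^{r'}},\qquad2\le r\le\infty,
\end{equation}
and if $i\d_tu=Hu+\cF$ on an interval containing $t_0$, then
\begin{equation}\label{eq:str}
\|u\|_{L^q_t\cL^r}\lesssim\|u(t_0)\|_2+\|\cF\|_{L^{\tilde q'}_t\cL^{\tilde r'}}.
\end{equation}
Here $(q,r)$ and $(\tilde q,\tilde r)$ are \emph{admissible}: $\frac2q+\frac nr=\frac n2$ and $2\le q\le\infty$, with $q>2$ if $n=2$. We fix the admissible pair $(q_1,r_1)=(2+\frac2n,2+\al)$. On a time interval $I$, we use the spaces
\[
W=L^{q_1}_t\cL^{r_1},\quad W'=L^{q_1'}_t\cL^{r_1'},\quad X=L^p_{t,z},\quad Y=L^{4+2\al}_tL^{2+\al}_yL^\infty_x,
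\]
\[
S=L^\infty_tL^2\cap L^2_t\cL^{\frac{2n}{n-2}}\quad(n\ge3),\qquad S=L^\infty_tL^2\cap L_t^{5/2}\cL^{10}\quad(n=2).
\]
Note that $S\subset W$.

\subsection{Anisotropic Gagliardo--Nirenberg inequalities}

Integrating $\d_x|f|^{1+k/2}$ gives the scale invariant inequality
\begin{equation}\label{eq:1D}
\|f\|_{L^\infty_x}^{1+k/2}\lesssim\|f\|_{L^k_x}^{k/2}\|\d_xf\|_{L^2_x},\qquad2\le k<\infty .
\end{equation}

\begin{lemma}\label{lem:GN}
Let $\ell=2+\frac4n$, $\eps>0$, and $u^\flat=\sum_N|\Delta_Nu|\mathbf 1_{\{|\Delta_Nu|\le\eps N^\beta\}}$. Then
\begin{gather}
\|u^\flat\|_X^p\lesssim\eps^{p-\ell}\|Au\|^\ell_{L^\ell_t\cL^\ell},\label{eq:flat}\\
\|u\|_X^p\lesssim\|Au\|_W^{q_1}\|Au\|_{L^\infty_tL^2}^{p-q_1},\qquad
\|u\|_Y^{2+\al}\lesssim\|u\|_X^{1+\al}\|Au\|_{L^\infty_tL^2}.\label{eq:XY}
\end{gather}
If $n=2$ and $(q,r)$ is admissible with $q<4$, then
\begin{equation}\label{eq:Linf}
\|f\|_\infty^4\lesssim\|Af\|_2^{4-q}\|Af\|_{\cL^r}^q .
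\end{equation}
\end{lemma}

\begin{proof}
Let $s=\frac12+\frac1\ell$. Bernstein's inequality, followed by interpolation between the exponents $2$ and $\infty$, yields
\[
\sum_NN^{s\ell}\|\Delta_Nf\|_\ell^\ell\lesssim\sum_N\|\Delta_N\nabla f\|_{\cL^\ell}^\ell\lesssim\|\nabla f\|_{\cL^\ell}^\ell .
\]
Since $s\ell=\beta(p-\ell)$, numbers $0\le c_N\le\eps N^\beta$ satisfy $(\sum c_N)^p\lesssim\eps^{p-\ell}\sup_NN^{s\ell}c_N^\ell$. This proves \eqref{eq:flat}. For $\eps=C\|Au\|_{L^\infty_tL^2}$ we have $|u|\le u^\flat$, and the first bound in \eqref{eq:XY} follows because $(\ell,\ell)$ is admissible and $\ell>q_1$. The second one is \eqref{eq:1D} with $k=p$. For \eqref{eq:Linf}, sum the bounds $\|\Delta_Nf\|_\infty\lesssim\min(N^{1/2}\|\nabla f\|_2,N^{1/2-2/q}\|\nabla f\|_{\cL^r})$.
\end{proof}

By \eqref{eq:1D} with $k=2$, we also have $\|f\|_{2+\al}^{2+\al}\lesssim\|f\|^{2+\al/2}_{\cL^{2n/(n-2)}}\|\d_xf\|_2^{\al/2}$, where $\frac{2n}{n-2}=\infty$ if $n=2$. With \eqref{eq:disp} and the density of $\cD$, this gives
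\begin{equation}\label{eq:lindecay}
\|e^{-itH}f\|_{2+\al}\to0\quad\text{as }|t|\to\infty,\qquad f\in\dZ .
\end{equation}

\subsection{Vector fields}

As in \cite{CG}, let $\cA$ be one of the operators $\mathrm{Id}$, $A$ and $y+it\nabla_y=e^{-itH}ye^{itH}$. Each commutes with $i\d_t-H$. By \eqref{eq:A} and gauge invariance, $\|\cA F(u)\|_{L^2_x}\lesssim\|u\|_{L^\infty_x}^\al\|\cA u\|_{L^2_x}$. H\"older's inequality then gives
\begin{equation}\label{eq:NL}
\begin{gathered}
\|\cA F(u)\|_{W'}\lesssim\|u\|_Y^\al\|\cA u\|_W,\\
\|F(u)-F(\tilde u)\|_{W'}\lesssim(\|u\|_Y^\al+\|\tilde u\|_Y^\al)\|u-\tilde u\|_W .
\end{gathered}
\end{equation}

\section{Cauchy problem}

\subsection{Local theory}

A \emph{solution} on an interval $I$ will mean a function $u$, belonging to $L^\infty(J;\dZ)\cap X(J)$ for every compact $J\subset I$, such that $i\d_tu=Hu+F(u)$ when tested against $\cD$. Then $\d_tu$ is bounded in the dual space $\dZ^*$. Since $\|f\|_2^2\le\|f\|_\dZ\|f\|_{\dZ^*}$,
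\begin{equation}\label{eq:holder}
\|u(t)-u(s)\|_2\le C(\|u\|_{L^\infty_t\dZ})|t-s|^{1/2},
\end{equation}
even though $u(t)$ need not lie in $L^2$. Moreover $F(u)\in L^2(J\times\R^d)$, and Duhamel's formula holds.

\begin{proposition}\label{prop:local}
$1.$ Each $u_0\in\dZ$ is the value at a given time $t_0$ of a unique maximal solution, defined on an open interval. Solutions are continuous in $\dZ$ and conserve the energy. If $u_0$ lies in $Z$ or $\tilde Z$, then $u$ is continuous in that space and conserves the mass.

$2.$ If $u$ is a solution with $\|u\|_{X(I)}<\infty$, then
\begin{equation}\label{eq:persist}
\|\cA u\|_{S(I)}+\|\cA F(u)\|_{W'(I)}\le C(E(u),\|u\|_{X(I)})\|\cA u(t_0)\|_2,
\end{equation}
and $e^{itH}u(t)$ converges at the endpoints of $I$, in each of the spaces $\dZ$, $Z$, $\tilde Z$ which contains $u(t_0)$. The solution extends past a finite endpoint. At an infinite endpoint, the limit $f$ satisfies $\|f\|_\dZ^2=E(u)$.

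$3.$ If $\|u_0\|_\dZ$ is small, then $u$ is global and $\|Au\|_{S(\R)}\lesssim\|u_0\|_\dZ$.
\end{proposition}

\begin{proof}
Let $f\in\dZ$, and let $I\ni t_0$ be a bounded interval on which $\|Ae^{-itH}f\|_W\le\eta$. Consider the map
\begin{equation}\label{eq:duhamel}
u\mapsto e^{-itH}f-i\int_{t_0}^te^{-i(t-s)H}F(u(s))ds
\end{equation}
on the set where $u-e^{-itH}f\in W$, $\|Au\|_W\le2\eta$ and $\|Au\|_S\le C\|f\|_\dZ$. This set is complete for the distance $\|u-\tilde u\|_W$. The integral in \eqref{eq:duhamel} lies in $W$, since $F(u)\in L^1_tL^2$. If $\eta\le\eta_0(\|f\|_\dZ)$, then $\|u\|_Y$ is small by \eqref{eq:XY}, and \eqref{eq:str} and \eqref{eq:NL} show that the map is a contraction of this set. When $f$ lies in $Z$ or $\tilde Z$, we may add the conditions $\|\cA u\|_S\le C\|\cA e^{-itH}f\|_2$ without changing $\eta_0$. This proves local existence and point~3. The difference of two solutions with the same data is locally in $W$, so uniqueness follows from \eqref{eq:NL}.

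If the norms of $u$ in $L^\infty_t\dZ$ and $X$ are finite, we can split the time interval into finitely many pieces on which $\|u\|_Y$ is small. Then \eqref{eq:NL} bounds $\cA u$ in $S$ and $\cA F(u)$ in $W'$, as long as $u$ is given by the above construction. These bounds give the limits of $e^{itH}u(t)$, and so the construction can be continued over the whole interval. Together with \eqref{eq:lindecay}, this proves everything except the conservation laws.

For the mass, pair the equation with $u$. For the energy, work on a compact interval, and set $u_\eps=e^{-\eps H}u$ and $R_\eps=F(u_\eps)-e^{-\eps H}F(u)$. Then
\[
\frac d{dt}E(u_\eps)=2\RE\langle AR_\eps,-iAu_\eps\rangle+2\RE\langle R_\eps,-ie^{-\eps H}F(u)\rangle .
\]
As $\eps\to0$, $Au_\eps\to Au$ in $W\cap L^\infty_tL^2$. Hence $u_\eps\to u$ in $X$, and $R_\eps\to0$ in $L^2_{t,z}$. Being bounded in $W'$, $AR_\eps$ tends weakly to zero in that space. The time integral of the right hand side therefore tends to zero.
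\end{proof}

\subsection{Unconditional uniqueness}

\begin{lemma}\label{lem:UU}
If $u\in C(I;Z)$ satisfies $i\d_tu=Hu+F(u)$, then $u$ is a solution in the above sense.
\end{lemma}

\begin{proof}
It suffices to argue near one time, so we may assume that $I$ is a short interval containing $0$.

\smallskip
\noindent{\bf Case $d\ge4$.} Let $\tilde u$ be the solution with $\tilde u(0)=u(0)$. By Sobolev's inequality and \eqref{eq:1D}, $\dZ$ embeds into $\cL^{2n/(n-2)}$ and into $L^{2n/(n-1)}_yL^\infty_x$. In particular $u-\tilde u\in S$. If $I$ is short, $u$ and $\tilde u$ stay within a small distance $\eta$, in $\dZ$, of some $\phi\in\cD$. The endpoint case of \eqref{eq:str} gives
$\|u-\tilde u\|_S\lesssim(|I|\|\phi\|_\infty^\al+\eta^\al)\|u-\tilde u\|_S$, so $u=\tilde u$.

\smallskip
\noindent{\bf Case $d=3$.} Here $W=L^3_t\cL^6$. Write $u=e^{-itH}u(0)+U$, and take $I$ so short that $\|Ae^{-itH}u(0)\|_W+\|AU\|_{L^\infty_tL^2}\le\eta\ll1$. Set $U_s=e^{-sH}U$ and
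\[
\Phi(L)=\sup\{\|AU_s\|_{W(J)}:\ s>0,\ J\subset I,\ |J|\le Ls\}.
\]
By the spectral theorem, \eqref{eq:1D} and duality, $e^{-sM_x}$ has the same $L^2\to L^k$ and $L^1\to L^2$ bounds as the free heat semigroup. Since $e^{-sH}=e^{-sM_x}e^{s\Delta_y/2}$, we get $\Phi(1)\lesssim\eta$. Clearly $\Phi(2L)\le2\Phi(L)$.

Fix $|J|\le Ls$, and write $\Phi=\Phi(L)$. We have $\|HU_\tau\|_6\lesssim\tau^{-2/3}\|AU_{\tau/2}\|_{\cL^6}$. Hence, for $\tau\le s$,
\[
\|HU_\tau\|_{L^\infty_tL^2}\lesssim\tau^{-1/2},\quad\|HU_\tau\|_{L^\infty_tL^6}\lesssim\tau^{-1},\quad\|HU_\tau\|_{L^3(J;L^6)}\lesssim\tau^{-1}s^{1/3}\Phi .
\]
Interpolate with the weights $\frac1{10},\frac12,\frac25$, and use $U-U_s=\int_0^sHU_\tau d\tau$. This gives
\[
\||U-U_s|^5\|_{L^{3/2}(J;L^1)}\lesssim s^{11/12}\Phi^2,
\]
whereas $Ae^{-sH}$ maps $L^1$ to $\cL^{6/5}$ with norm $O(s^{-11/12})$. Next, $h=e^{-itH}u(0)+U_s$ satisfies $\|h\|^4_{L^4(J;L^\infty)}\lesssim(\eta+\Phi)^3$ by \eqref{eq:Linf}, so
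\[
\|AF(h)\|_{L^1(J;L^2)}+s^{-1/2}\||h|^4(U-U_s)\|_{L^1(J;L^2)}\lesssim(\eta+\Phi)^3 .
\]
Since $|F(u)-F(h)|\lesssim|h|^4|U-U_s|+|U-U_s|^5$, \eqref{eq:str} yields $\Phi\lesssim\eta+\Phi^2+(\eta+\Phi)^3$. By induction over dyadic $L$, $\Phi(L)\lesssim\eta$ for all $L$. Letting $s\to0$, we find $Au\in W(I)$, and $u\in X(I)$ by \eqref{eq:XY}.
\end{proof}

\subsection{Global existence}

Let $\Lambda(E)$ be the supremum of $\|u\|_{X(I)}^p$ over all potentials, all intervals $I$, and all solutions on $I$ of energy at most $E$. The main point of the paper is the following statement, proved in Sections~\ref{sec:crit} and~\ref{sec:ac}.

\begin{theorem}\label{theo:main}
For every $E\ge0$, $\Lambda(E)<\infty$.
\end{theorem}

Together with Proposition~\ref{prop:local} and Lemma~\ref{lem:UU}, it implies Theorems~\ref{theo:cauchy} and~\ref{theo:AC}.

\section{Existence of wave operators}

We deduce Theorem~\ref{theo:wave} from Theorem~\ref{theo:main}. Let $u_-\in Z$. For $T$ large, $\|Ae^{-itH}u_-\|_W\le\eta_0$ on $I=(-\infty,-T]$. The contraction argument for \eqref{eq:duhamel} applies with $f=u_-$ and $t_0=-\infty$. Indeed, the boundedness of $I$ was only used to place the integral in $W$, and this now follows from the condition $\|u\|_S\le C\|u_-\|_2$ and \eqref{eq:NL}. The fixed point satisfies
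\[
\|\cA(u(t)-e^{-itH}u_-)\|_2\lesssim\|\cA F(u)\|_{W'((-\infty,t])}\to0\quad\text{as }t\to-\infty,
\]
where $\cA=y+it\nabla_y$ is included if $u_-\in\tilde Z$. It extends to $\R$ by Theorem~\ref{theo:cauchy}.

Let $\tilde u\in C(\R;Z)$ be another solution with the same asymptotic state. By \eqref{eq:bound} and \eqref{eq:persist}, $\tilde u\in W(\R)\cap Y(\R)$, so $\tilde u$ satisfies the same integral equation. By \eqref{eq:NL}, $\tilde u=u$ near $t=-\infty$, and hence everywhere.

\section{Critical solutions}\label{sec:crit}

By Proposition~\ref{prop:local}, $\Lambda(E)\lesssim E^{p/2}$ for small $E$. We suppose from now on that Theorem~\ref{theo:main} fails, so that
\[
E_c=\sup\{E:\ \Lambda(E)<\infty\}\in(0,\infty).
\]
A \emph{critical solution} is a maximal solution, for some potential, which has energy $E_c$ and infinite $X$ norm in both time directions. We construct one by a profile decomposition in the manner of \cite{BG,KM}. The decomposition is applied to the nonlinear solutions themselves, so no perturbation theorem is needed. On the torus, Kwak \cite{Kw} also carried out a concentration-compactness argument without the classical stability theory.

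\subsection{Profiles}

\begin{lemma}\label{lem:weak}
Let $u_k$ be solutions on compact intervals $J_k\ni0$, for arbitrary potentials, with $E(u_k)$ and $\|u_k\|_{X(J_k)}$ bounded. Extend $u_k$ continuously to $\R$ so as to be constant on each side of $J_k$. After extraction, the potentials converge, the endpoints of $J_k$ converge to those of a closed interval $J$, and $u_k\to U$ in $C_{\rm loc}(\R;L^2_{\rm loc})$, where $U\in X(J)$ is a solution on $J$ for the limit potential. Similarly, if $\|f_k\|_{\dZ_k}$ is bounded and $f_k\rightharpoonup f$ in $\dot H^1$, then $e^{-itH_k}f_k\rightharpoonup e^{-itH}f$.
\end{lemma}

\begin{proof}
Compactness follows from \eqref{eq:holder} and the theorems of Rellich and Ascoli. Lemma~\ref{lem:pot} allows us to pass to the limit in the equation tested against $\cD$. The linear case is the same.
\end{proof}

A \emph{frame} is a sequence $(t_k,z_k,N_k)$ with $t_k\in J_k$, such that either $t_k\equiv0$ or $N_k^2t_k\to\pm\infty$. Its \emph{profile} is the limit $U$ of $g_ku_k(t_k+t/N_k^2)$ given by Lemma~\ref{lem:weak}, where $g_k=(z_k,N_k)$. We denote by $J_\pm$ the limit of the intervals $N_k^2(J_k\cap\R_\pm-t_k)$. Unless $t_k\equiv0$, one of $J_+$ and $J_-$ is empty. Two frames are \emph{orthogonal} if
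\begin{equation}\label{eq:orth}
|\log(N_k/N_k')|+N_k^2|t_k-t_k'|+N_k|z_k-z_k'|\to\infty .
\end{equation}

\begin{proposition}\label{prop:profiles}
Let $u_k$ be as in Lemma~\ref{lem:weak}. After extraction, there is a finite family of frames whose profiles satisfy
\begin{gather}
\sum_jE(U^j)\le\limsup_{k\to\infty}E(u_k),\label{eq:decE}\\
\limsup_{k\to\infty}\|u_k\|^p_{X(J_k\cap\R_\pm)}\le1+\sum_j\|U^j\|^p_{X(J^j_\pm)}.\label{eq:decX}
\end{gather}
One frame of the family may be prescribed in advance.
\end{proposition}

\begin{proof}
We first prove \eqref{eq:decE} for any finite family of pairwise orthogonal frames. Let $L^j$ be the weak limit of $g_k^je^{-it_k^jH_k}u_k(0)$. Take test functions $\phi^j$ for the respective limit potentials, and set $\phi_k^j=e^{it_k^jH_k}(g_k^j)^{-1}\phi^j$. We claim that $\langle\phi_k^i,\phi_k^j\rangle_{\dZ_k}\to0$ for $i\ne j$. We may assume $N_k^i\gtrsim N_k^j$. By Lemma~\ref{lem:pot}, it is enough that $g_k^je^{-it_k^jH_k}\phi_k^i\to0$ in $L^2_{\rm loc}$. If $N_k^i/N_k^j\to\infty$, the $L^2$ norm of this function tends to zero. If the scales are comparable and the times separate, we use \eqref{eq:disp}. If only the centers separate, we use the bound $|\frac d{dt}\|\chi\psi\|_2|\le\|\nabla\chi\|_\infty\|\nabla\psi\|_2$, valid for linear solutions $\psi$, with $\chi$ a cut-off to a large ball. This proves the claim. Expanding $\|u_k(0)-\sum_j\phi_k^j\|_{\dZ_k}^2\ge0$ and letting $\phi^j\to L^j$, we obtain
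\begin{equation}\label{eq:bessel}
\sum_j\|L^j\|_\dZ^2\le\liminf_{k\to\infty}\|u_k(0)\|^2_{\dZ_k}.
\end{equation}

For the frames with $t_k^j\equiv0$, we have $U^j(0)=L^j$. For fixed $R$ and large $k$, the corresponding sets
$\{N_k^j|z-z_k^j|<R,\ R^{-1}<(N_k^j)^{-\beta}|u_k(0)|<R\}$ are disjoint. By Fatou's lemma, the sum of $\|U^j(0)\|_{2+\al}^{2+\al}$ over these frames is at most $\liminf\|u_k(0)\|_{2+\al}^{2+\al}$.

Consider now a frame with, say, $\tau_k=N_k^2t_k\to+\infty$. In the rescaled variables, \eqref{eq:disp} and \eqref{eq:persist} give
\[
\Big\|\nabla_y\int_{-\tau_k}^{-T}e^{isH_k}F(u_k(s))ds\Big\|_{\cL^{r_1}}\lesssim T^{-1/q_1}\|AF(u_k)\|_{W'}\lesssim T^{-1/q_1}.
\]
Passing to the weak limit, $\|\nabla_y(e^{-iTH}U^j(-T)-L^j)\|_{\cL^{r_1}}\lesssim T^{-1/q_1}$. Thus $L^j$ is the limit of $e^{itH}U^j(t)$ at $-\infty$, and $E(U^j)=\|L^j\|_\dZ^2$ by Proposition~\ref{prop:local}. With \eqref{eq:bessel}, this proves \eqref{eq:decE}.

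We now choose the frames. By \eqref{eq:flat} and \eqref{eq:persist}, we can fix $\eps$ such that $\|2u_k^\flat\|_{X(J_k)}\le1$. Let
\[
\mathcal G_k=\{(t,z,N):\ t\in J_k,\ |\Delta_Nu_k(t,z)|>\eps N^\beta\}.
\]
Start with the prescribed frame, if any. As long as it is possible after extraction, add a sequence of points of $\mathcal G_k$ which is orthogonal to the previous frames, replacing $t_k$ by $0$ if $N_k^2t_k$ is bounded. Each new profile has energy $\gtrsim\eps^2$, so the process stops, by \eqref{eq:decE}. At that stage, for large $k$, every point of $\mathcal G_k$ is within a fixed distance $R$ of one of the frames, in the sense of \eqref{eq:orth}. Therefore
\[
|u_k|\le u_k^\flat+C\sum_j(N_k^j)^\beta\mathbf 1_{Q_k^j},\qquad Q_k^j=\{(N_k^j)^2|t-t_k^j|+N_k^j|z-z_k^j|\le R\},
\]
and so
\[
|u_k|^p\le(2u_k^\flat)^p+\sum_j\mathbf 1_{Q_k^j}\min\big(|u_k|,C'(N_k^j)^\beta\big)^p .
\]
After rescaling, bounded convergence applies to each term of the sum. This gives \eqref{eq:decX}.
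\end{proof}

\subsection{Compactness}

\begin{proposition}\label{prop:PS}
Let $u_k$ be solutions on $I_k\ni0$, with $\limsup E(u_k)\le E_c$ and $\|u_k\|_{X(I_k\cap\R_\pm)}\to\infty$ for both signs. After extraction, there are symmetries $g_k=(z_k,N_k)$ such that the rescaled potentials converge, and a critical solution $U$ for the limit potential, with the following property. Every compact interval $J$ of the lifespan of $U$ lies in $N_k^2I_k$ for large $k$, and $g_ku_k(\cdot/N_k^2)\to U$ in $C(J;\dot H^1)$.
\end{proposition}

\begin{proof}
There is $C_*$ such that $\Lambda(E)\le C_*E$ for $E\le E_c/2$. Let $B>1+C_*E_c$, choose $J_k\subset I_k$ with $\|u_k\|^p_{X(J_k\cap\R_\pm)}=B$, and apply Proposition~\ref{prop:profiles}. The profiles of energy at most $E_c/2$ contribute at most $C_*E_c$ to \eqref{eq:decX}. So there is a profile $U$ of energy larger than $E_c/2$. It is unique by \eqref{eq:decE}, and
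\begin{equation}\label{eq:big}
\|U\|_{X(J_\pm)}^p\ge B-1-C_*E_c>0
\end{equation}
for both signs. In particular, its frame has $t_k\equiv0$.

Extend $U$ to a maximal solution. Repeat the argument for a sequence $B\to\infty$, with this frame prescribed, and extract a diagonal subsequence. By uniqueness, the large profile is always a restriction of $U$. By \eqref{eq:big}, $U$ has infinite norm in both directions, and the intervals $J_-\cup J_+$ exhaust its lifespan. Hence $E(U)=E_c$, and $U$ is critical.

If $s_k\to s$ in the lifespan of $U$, then $g_ku_k(s_k/N_k^2)\rightharpoonup U(s)$. Each of the three terms of the energy is lower semicontinuous, and no energy is lost in the limit. So each term converges, and the convergence is strong in $\dot H^1$.
\end{proof}

By the definition of $E_c$, a sequence as in Proposition~\ref{prop:PS} exists. Hence critical solutions exist. If $u$ is one of them, we define $N(t)>0$ by
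\[
\|\nabla e^{\Delta/N(t)^2}u(t)\|_2=\frac12\|\nabla u(t)\|_2 .
\]
This number depends continuously on $u(t)\in\dot H^1\setminus\{0\}$, and scales like a frequency. Proposition~\ref{prop:PS} applies to $u(t_k+\cdot)$ for any sequence of times $t_k$, and then $N(t_k)/N_k$ has a positive finite limit. In particular,
\begin{equation}\label{eq:compact}
\{N(t)^{-\beta}u(t,\cdot/N(t))\}\text{ is relatively compact in $\dot H^1\setminus\{0\}$, up to translations.}
\end{equation}

\begin{lemma}\label{lem:crit}
Every critical solution is global, and satisfies
\begin{equation}\label{eq:lowfreq}
\lim_{c\to0}\ \sup_{t\in\R}\Big(\|P_{\le cN(t)}u(t)\|_\dZ+cN(t)\|P_{>cN(t)}u(t)\|_2\Big)=0 .
\end{equation}
Moreover, there is a critical solution with $N(t)\ge1$ for all $t\in\R$.
\end{lemma}

\begin{proof}
Suppose that the lifespan has a finite endpoint $T$. By Proposition~\ref{prop:PS}, $|T-t|N(t)^2$ is bounded from below. So $N(t)\to\infty$, and $u(t)\rightharpoonup0$ as $t\to T$ by \eqref{eq:compact}. Then \eqref{eq:holder} gives $\|u(s)\|_2\lesssim|T-s|^{1/2}$. By conservation of mass $u=0$, which is absurd.

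The second term in \eqref{eq:lowfreq} tends to zero by \eqref{eq:compact} and dominated convergence in Fourier variables. For the first one, take times $t_k$ and $c_k\to0$. After extraction, $f_k=g_ku(t_k)\to f$ in $\dot H^1$, and $\|f_k\|_{\dZ_k}\to\|f\|_\dZ$. Let $\Pi_k$ be the sharp cut-off to the $y$-frequencies larger than $c_k^{1/2}$; it is an orthogonal projection in $\dZ_k$. Since $\Pi_kf_k\to f$ in $\dot H^1$, Lemma~\ref{lem:pot} gives $\liminf\|\Pi_kf_k\|_{\dZ_k}\ge\|f\|_\dZ$. Hence $\|f_k-\Pi_kf_k\|_{\dZ_k}\to0$, as required.

Since the limits in Proposition~\ref{prop:PS} are global, for each $T>0$ there is $C_T$ such that $N(t)\le C_TN(s)$ whenever $|t-s|\le TN(s)^{-2}$. We claim that for some $s_T$,
\[
N(t)\ge N(s_T)/2\quad\text{whenever }|t-s_T|\le TN(s_T)^{-2}.
\]
Otherwise, there are times $t_j$ with $|t_{j+1}-t_j|\le TN(t_j)^{-2}$ and $N(t_{j+1})<N(t_j)/2$. Then $|t_j-t_0|\le TN(t_j)^{-2}$, so $2^jN(t_j)\le N(t_0)\le C_TN(t_j)$ for all $j$, which is impossible. Apply Proposition~\ref{prop:PS} to $u(s_T+\cdot)$ as $T\to\infty$. The limit satisfies $\inf_\R N>0$, and it remains to rescale it.
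\end{proof}

\subsection{The scale of the potential}

Following the definition of Shen's auxiliary function \cite{Sh}, we set
\[
\rr(x)=\sup\{r\ge0:\ (x-r,x+r)\subset\Omega,\ r\mu((x-r,x+r))\le1\}.
\]
This quantity scales like a length. Unless the potential is $(\R,0)$, it is finite and $1$-Lipschitz. If $r>\rr(x)$, then the infimum of $|f|^2$ over $(x-r,x+r)$ is at most $r\int|f|^2d\mu$. The fundamental theorem of calculus therefore gives
\begin{equation}\label{eq:poincare}
|f(x,y)|\lesssim\rr(x)^{1/2}\|Af(\cdot,y)\|_{L^2_x},\qquad f\in\dZ .
\end{equation}
The next lemma is the only place where we use the theorem of \cite{CKSTT}: for $d=3$ and $V=0$, every datum in $\dot H^1(\R^3)$ generates a global solution which belongs to $L^{10}(\R\times\R^3)$.

\begin{lemma}\label{lem:NC}
Let $d=3$, and let $u$ be a critical solution. For every $\eta>0$, there is $c_0\in(0,\frac12)$ such that
\[
\|u(t)\|_{L^6(|x-x_0|<c_0\rr(x_0))}\le\eta\qquad\text{for all }t,x_0\in\R .
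\]
\end{lemma}

\begin{proof}
By \cite{CKSTT}, there is no critical solution for $(\R,0)$. In particular $\rr$ is finite. Suppose that the bound fails for $c_0=1/k$ at $(t_k,x_k)$. Apply Proposition~\ref{prop:PS} to $u(t_k+\cdot)$, and let $\tilde x_k$ and $r_k$ be the images of $x_k$ and $\rr(x_k)$ under the symmetries. The rescaled data converge in $L^6$. So $r_k/k$ is bounded from below, and $|\tilde x_k|\le r_k/k+C$. The intervals $(\tilde x_k-r_k,\tilde x_k+r_k)$ thus exhaust $\R$. They lie in $\Omega_k$, and their $\mu_k$-measure is at most $1/r_k\to0$. The limit potential is then $(\R,0)$, a contradiction.
\end{proof}

\section{Asymptotic completeness}\label{sec:ac}

We now show that critical solutions do not exist. Implicit constants may depend on $E_c$.

\subsection{Morawetz estimates}

We use the interaction Morawetz identity of \cite{CKSTT,PV} with a weight depending only on $y$, as in \cite{ACS,TV16,CG}. Let $u$ and $v$ be two solutions of energy $O(1)$ on a compact interval $I\ni0$, with $w=u-v\in C(I;Z)$. We assume either that $v=0$, or that $d\le5$, so that $\al>1$. Set
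\[
\rho(t,y)=\int|w|^2dx,\qquad D(t)=\big\||\nabla_y|^{\frac{3-n}2}\rho(t)\big\|_{L^2_y}^2,\qquad m=\|w\|_{L^\infty(I;L^2)},
\]
\[
\Theta=|v|+|\nabla_yv|,\qquad\cE=\int_I\int_{\R^d}\big(\Theta^\al|w|^2+\Theta|w|^{1+\al}\big)dzdt .
\]
Up to a positive constant, $D=\iint|y-y'|^{-1}\nabla\rho(y)\cdot\nabla\rho(y')dydy'$. By the Hardy--Littlewood--Sobolev inequality, this integral converges absolutely and is $O(\|w\|_Z^4)$.

\begin{proposition}\label{prop:mor}
We have
\[
m^2\le\|w(0)\|_2^2+C\cE,\qquad\int_ID(t)dt\lesssim m^3+(m+m^2)\cE .
\]
\end{proposition}

\begin{proof}
In this proof, $\nabla=\nabla_y$. We have $i\d_tw=Hw+\cF$, where $\cF=F(v+w)-F(v)\in L^2_{t,z}$. Identify $\C$ with $\R^2$, and set
\[
j=\IM\int\bar w\nabla w\,dx,\qquad T=\RE\int\nabla\bar w\otimes\nabla w\,dx .
\]
These densities are unchanged when $w$ is replaced by $e^{itM_x}w$, so they obey the same laws as for $V=0$:
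\[
\d_t\rho+\diver j=s,\qquad\d_tj+\diver T=\frac14\nabla\Delta\rho+f,
\]
where $s=2\IM\int\bar w\cF dx$ and $f=2\int\cF\cdot\nabla w\,dx-\nabla\int\cF\cdot w\,dx$.

Let $G(\zeta)=|\zeta|^{2+\al}/(2+\al)$, and
\[
\tilde G=G(v+w)-G(v)-F(v)\cdot w,\qquad R=\cF-F'(v)w .
\]
Then $\nabla\tilde G=\cF\cdot\nabla w+R\cdot\nabla v$. Hence $f=-\nabla\pi-2\int R\cdot\nabla v\,dx$, where
\[
\pi=\int(\cF\cdot w-2\tilde G)dx=\int\!\!\int_0^1(2\theta-1)F'(v+\theta w)w\cdot w\,d\theta dx .
\]
Write $\pi=\frac\al{2+\al}\int|w|^{2+\al}dx+\pi_1$. The quantities $s$, $\pi_1$ and $R\cdot\nabla v$ vanish if $v=0$. If $\al>1$, then $|F'(\zeta)-F'(\zeta')|\lesssim|\zeta-\zeta'|(|\zeta|+|\zeta'|)^{\al-1}$, and therefore
\begin{equation}\label{eq:errors}
\|s\|_{L^1_{t,y}}+\|\pi_1\|_{L^1_{t,y}}+\|R\cdot\nabla v\|_{L^1_{t,z}}\lesssim\cE .
\end{equation}
This proves the bound on $m$.

Let $a(y)=(\delta^2+|y|^2)^{1/2}$ and $\mathcal M=\iint\rho'\,\nabla a\cdot j\,dydy'$, where $a$ is evaluated at $y-y'$ and a prime denotes evaluation at $y'$. Then $|\mathcal M|\lesssim m^3$, and
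\begin{align*}
\frac{d\mathcal M}{dt}={}&\iint\nabla^2a:(\rho'T-j'\otimes j)+\frac14\iint\Delta a\,\nabla\rho\cdot(\nabla\rho)'+\iint\rho'\,\Delta a\,\pi\\
&+\iint s'\,\nabla a\cdot j-2\iint\rho'\,\nabla a\cdot\int R\cdot\nabla v\,dx .
\end{align*}
To justify this, apply the conservation laws to $P_{\le\la}w$ and $P_{\le\la}\cF$, let $\la\to\infty$, and only then rewrite $f$. The first integral is nonnegative, by symmetrization in $(y,y')$ and the Cauchy--Schwarz inequality, since $\nabla^2a\ge0$. The contribution of $\pi-\pi_1$ is nonnegative too. Moreover,
\[
0\le\Delta a*\rho=\nabla a*\nabla\rho\le2\|w\|_2\|\nabla w\|_2\lesssim m,\qquad\|j\|_{L^1_y}\lesssim m .
\]
By \eqref{eq:errors}, the terms containing $\pi_1$, $s$ and $R$ have time integral $O((m+m^2)\cE)$. Finally, $\Delta a\le n/|y|$ and $\Delta a\to(n-1)/|y|$ as $\delta\to0$, so the second integral tends to a positive multiple of $D$.
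\end{proof}

\subsection{Removing the low frequencies}

A critical solution may have infinite mass. For $d\le5$, we subtract from it the small solution generated by its low frequencies.

\begin{proposition}\label{prop:low}
Let $d\le5$, and let $u$ be a critical solution. There are $\eps_0,C>0$, which are the same for all rescalings and translates of $u$, with the following property. Suppose that
\[
\|P_{\le1}u(0)\|_\dZ+\|P_{>1}u(0)\|_2\le\eps\le\eps_0,
\]
let $v$ be the solution with $v(0)=P_{\le1}u(0)$, and let $w=u-v$. Then
\[
\|v\|_{L^\infty(\R;\dZ)}+\|w\|_{L^\infty(\R;L^2)}^2+\int_\R D(t)dt\le C\eps .
\]
\end{proposition}

The proof occupies this subsection and the next two. By Proposition~\ref{prop:local}, $v$ is global and $\|Av\|_S\lesssim\eps$. By \eqref{eq:holder}, $w\in C(\R;Z)$. Since $\al>1$, \eqref{eq:A} and \eqref{eq:XY} give
\[
\|A\delta_hF(v)\|_{W'}\lesssim\|v\|_Y^\al\|A\delta_hv\|_W+\|v\|_Y^{\al-1}\|\delta_hv\|_Y\|Av\|_W\lesssim\eps^\al\|A\delta_hv\|_S .
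\]
Hence $\|A\delta_hv\|_S\lesssim\eps|h|$, that is,
\begin{equation}\label{eq:v}
\|A\d_y^\gamma v\|_{S(\R)}\lesssim\eps,\qquad|\gamma|\le1 .
\end{equation}
If $d=3$, then $F$ is a polynomial and $\|A(f_1\cdots f_5)\|_{W'}\lesssim\prod\|Af_i\|_S$. By induction, the same argument gives \eqref{eq:v} for $|\gamma|\le4$.

In view of Proposition~\ref{prop:mor} and a continuity argument, it suffices to show, for compact intervals $I\ni0$, that
\begin{equation}\label{eq:boot}
m^2+\int_ID(t)dt\le1\quad\Longrightarrow\quad\cE\lesssim\eps .
\end{equation}
We assume the left hand inequality in what follows. Recall also that $\|\nabla w(t)\|_2\lesssim1$.

\subsection{The cases $d=4$ and $d=5$}

We first note that
\begin{equation}\label{eq:Theta}
\|\Theta\|_{L^\theta_tL^k_yL^\infty_x}\lesssim\eps\qquad\text{for }\theta\in\Big\{2\al,\frac{11}4\Big\},\quad\frac2\theta+\frac nk=\beta .
\end{equation}
Indeed, let $(q,r)$ be admissible with $\frac1q=\frac2\theta-\frac12$. In each case $r<n$. For $f=\d_y^\gamma v$ with $|\gamma|\le1$, \eqref{eq:v} and Sobolev's inequality bound $f$ in $L^q_t\cL^{nr/(n-r)}$ and $\d_xf$ in $L^2_t\cL^{2n/(n-2)}$. Then \eqref{eq:Theta} follows from $\|f\|_{L^\infty_x}^2\lesssim\|f\|_{L^2_x}\|\d_xf\|_{L^2_x}$. For $\theta=2\al$, it reads $\|\Theta^\al\|_{L^2_tL^n_yL^\infty_x}\lesssim\eps^\al$.

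Let $w_1=P_{\le1}w$, and $w_\la=P_\la w$ for dyadic $\la\ge2$. Set
\[
b=\sup_{\la\ge1}\la^{-5/9}\|w_\la\|_{S(I)},
\]
which is finite because $w\in C(I;Z)$. We claim that $b\lesssim1$. Interpolation with $\|w_\la\|_{L^\infty_tL^2}\lesssim\la^{-1}$ gives
\begin{equation}\label{eq:wla}
\|w_\la\|_{L^q_t\cL^r}\lesssim b^{2/q}\la^{\frac{28}{9q}-1}\qquad\text{for admissible }(q,r).
\end{equation}
In particular $\|w\|_{L^4_t\cL^{2n/(n-1)}}\lesssim b^{1/2}$. Now $|\cF|\lesssim|v|^\al|w|+|w|^{1+\al}$, and the first term is $O(b^{1/2})$ in the dual space $L^{4/3}_t\cL^{2n/(n+1)}$. For the second one, \eqref{eq:1D} gives
\[
\||w|^{1+\al}\|_{L^2_x}\lesssim\|w\|_{L^2_x}^{1+\al/2}\|\d_xw\|_{L^2_x}^{\al/2}.
\]

\smallskip
\noindent{\bf Case $d=4$.} Here $\al=2$ and $D=\|\rho\|_{L^2_y}^2$. So $\||w|^3\|_{L^2_t\cL^1}\lesssim\|\rho\|_{L^2_{t,y}}\le1$. At frequency $\la$, Bernstein's inequality from $\cL^1$ to $\cL^{6/5}$ costs $\la^{1/2}\le\la^{5/9}$. By \eqref{eq:str}, $b\lesssim1+b^{1/2}$.

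\smallskip
\noindent{\bf Case $d=5$.} Here $\al=4/3$ and $D=c\iint\rho\rho'|y-y'|^{-3}$. If $\phi_\la$ is the convolution kernel defining $w_\la$, then $\|w_\la\|_{L^2_x}^2\lesssim|\phi_\la|*\rho$ and $|\phi_\la|*|\phi_\la|\lesssim\la|y|^{-3}$. Hence $\|w_\la\|_{L^4_t\cL^4}\lesssim\la^{1/4}$, and
\[
\|w_\la\|_{L^{10/3}_t\cL^3}\le\|w_\la\|_{L^2_t\cL^4}^{8/15}\|w_\la\|_{L^4_t\cL^4}^{2/15}\|w_\la\|_{L^\infty_tL^2}^{1/3}\lesssim b^{8/15}\la^{-1/270}.
\]
Summing over $\la$, we get $\||w|^{7/3}\|_{L^2_t\cL^{9/8}}\lesssim\|w\|_{L^{10/3}_t\cL^3}^{5/3}\lesssim b^{8/9}$. Bernstein's inequality from $\cL^{9/8}$ to $\cL^{4/3}$ costs $\la^{5/9}$. By \eqref{eq:str}, $b\lesssim1+b^{1/2}+b^{8/9}$.

\smallskip
In both cases $b\lesssim1$, and so $\iint\Theta^\al|w|^2\lesssim\eps^\al$. For the other part of $\cE$, take $\theta=\frac{11}4$ in \eqref{eq:Theta}, and define $\omega$, $q$ and $\tilde r$ by
\[
\omega=\frac{3+\al}2,\qquad\frac\omega q=\frac7{11},\qquad\frac\omega{\tilde r}=1-\frac1k-\frac{\al-1}4 .
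\]
Since $\int|w|^{1+\al}dx\lesssim\|w\|_{L^2_x}^\omega\|\d_xw\|_{L^2_x}^{(\al-1)/2}$, we have $\iint\Theta|w|^{1+\al}\lesssim\eps\|w\|^\omega_{L^q_t\cL^{\tilde r}}$. From $n\al=4+\al$ we compute $\omega(\frac n2-\frac2q-\frac n{\tilde r})=\frac{\al-1}2$. By \eqref{eq:wla} and Bernstein's inequality,
\[
\|w_\la\|^\omega_{L^q_t\cL^{\tilde r}}\lesssim\la^{\frac{\al-1}2+\frac{196}{99}-\omega}=\la^{-2/99}.
\]
Summing over $\la$ proves \eqref{eq:boot}.

\subsection{The case $d=3$}

Here $\al=4$. By \eqref{eq:Linf} and \eqref{eq:v}, $\|\Theta\|_{L^4_tL^\infty}\lesssim\eps$, so $\iint\Theta^4|w|^2\lesssim\eps^4$. It remains to prove
\begin{equation}\label{eq:goal}
\int_I\int_{\R^3}\Theta|w|^5dzdt\lesssim\eps .
\end{equation}
Below, $J$ runs over the intervals $I\cap[l,l+1]$, $l\in\mathbb Z$.

\smallskip
\noindent{\bf Step 1: bounds on $\Theta$.} We claim that
\begin{equation}\label{eq:ThetaJ}
\sum_J\|\Theta\|_{L^\infty(J\times\R^3)}^4\lesssim\eps^4,\qquad
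\sum_J\|\rr^{-1/2}\Theta\|_{L^\infty(J\times\Omega\times\R^2)}^{5/2}\lesssim\eps^{5/2}.
\end{equation}
Let $\psi(t)=\sum_{|\gamma|\le2}\|A\d_y^\gamma v(t)\|_{\cL^{10}}$. By \eqref{eq:Linf}, \eqref{eq:poincare} and Sobolev's inequality in $y$, we have $\Theta^4\lesssim\eps^{3/2}\psi^{5/2}$ and $\Theta\lesssim\rr^{1/2}\psi$. By \eqref{eq:Linf} and \eqref{eq:v}, the functions $\d_y^\gamma v$ with $|\gamma|\le2$ are $O(\eps)$ in $L^\infty_{t,z}$. Using \eqref{eq:v} again, we see that
\[
\d_t\big(e^{itM_x}A\d_y^\gamma v\big)=e^{itM_x}\Big(\frac i2A\d_y^\gamma\Delta_yv-iA\d_y^\gamma F(v)\Big)
\]
is $O(\eps)$ in $L^{5/2}_t\cL^{10}$. Sobolev's inequality in $t$ gives $\sum_J\sup_J\psi^{5/2}\lesssim\eps^{5/2}$, and \eqref{eq:ThetaJ} follows.

\smallskip
\noindent{\bf Step 2: smoothing where the potential is weak.} We show that
\begin{equation}\label{eq:smooth}
\int_J\|P_{>\la}w\|_{L^6(\rr\ge r)}^2dt\lesssim\frac1{\la^2}+\frac1{\la r},\qquad\la,r>0 .
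\end{equation}
As in \cite{BGT}, the idea is to use the free Strichartz estimates on time intervals adapted to the frequency.

Take $c_0$ from Lemma~\ref{lem:NC}, for a small absolute constant $\eta$. Choose a maximal $\frac12c_0r$-separated family of points $x_i$ in $\{\rr\ge r\}$. Let $\chi_i(x)$ be a smooth cut-off, equal to $1$ for $|x-x_i|\le\frac12c_0r$ and supported in $|x-x_i|<c_0r$. These supports have bounded overlap, lie in $\Omega$, and have $\mu$-measure at most $1/r$. For $0<|h|\le r$, the function $U=\delta_hu$ satisfies $\|U\|_2\lesssim|h|$, $\|\nabla U\|_2\lesssim1$, and
\[
\Big(i\d_t+\frac12\Delta\Big)(\chi_iU)=\chi_i\delta_hF(u)+\chi_i'\d_xU+\frac12\chi_i''U+\chi_iU\mu .
\]

We estimate $\chi_iU$ in $L^2_tL^6$ on an interval $[t_0,t_0+\tau]$, with $\tau=|h|r$, by the endpoint Strichartz estimate on $\R^3$ \cite{KT}. By Lemma~\ref{lem:NC}, $\|\chi_i\delta_hF(u)\|_{6/5}\le C\eta^4\|\chi_iU\|_6$ with an absolute constant $C$, so this term is absorbed. For the last term, recall that $\|e^{it\Delta/2}f\|_{L^4_tL^\infty_xL^2_y}\lesssim\|f\|_2$, by the one-dimensional Strichartz estimate. By duality and the Christ--Kiselev lemma \cite{CK}, which applies since $4/3<2$, the free Duhamel operator maps $L^{4/3}_tL^1_xL^2_y$ to $L^2_tL^6$. Mollification in $x$ extends this to measures. Therefore
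\[
\|\chi_iU\|_{L^2_tL^6}\lesssim\|\chi_iU(t_0)\|_2+\Big\|\chi_i'\d_xU+\frac12\chi_i''U\Big\|_{L^1_tL^2}+\frac1r\|\chi_iU\|_{L^{4/3}_tL^\infty_xL^2_y}.
\]
At each time, $\sum_i\|\chi_iU\|_{L^\infty_xL^2_y}^2\lesssim\|U\|_2(\|\d_xU\|_2+\|U\|_2/r)\lesssim|h|$. Squaring and summing over $i$, we get
\[
\int_{t_0}^{t_0+\tau}\|U\|_{L^6(\rr\ge r)}^2dt\lesssim|h|^2+\frac{\tau^2}{r^2}+\frac{\tau^{3/2}|h|}{r^2}\lesssim|h|^2 .
\]
We cover $J$ by at most $1+1/\tau$ such intervals, and use $\|\delta_hv\|_6\lesssim|h|$. This gives
\[
\int_J\|\delta_hw\|^2_{L^6(\rr\ge r)}dt\lesssim|h|^2+|h|/r .
\]
The same bound is trivial for $|h|>r$. Since $P_{>\la}w$ is the integral of $-\delta_hw$ against the kernel of $P_{\le\la}$, \eqref{eq:smooth} follows.

\smallskip
\noindent{\bf Step 3: decomposition in $x$.} For dyadic $\kappa\ge1$, let $T_\kappa$ be the average over $[x-1/\kappa,x+1/\kappa]$. Write $w=\sum_\kappa w^\kappa$, where $w^1=T_1w$ and $w^\kappa=(T_\kappa-T_{\kappa/2})w$ for $\kappa\ge2$. Then
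\[
\|w^\kappa\|_2\lesssim\kappa^{-1},\quad\|\d_xw^\kappa\|_2\lesssim1,\quad
\|w^\kappa\|_{L^2_x}+\kappa^{-1/2}\|w^\kappa\|_{L^\infty_x}\lesssim\rho^{1/2}.
\]
Hence $\int|w^\kappa|^5dx\lesssim\kappa^{3/2}\rho^2\|w^\kappa\|_{L^2_x}$. Since $\|\rho\|_{L^4_y}^2\lesssim D$ by Sobolev's inequality,
\begin{equation}\label{eq:l1}
\sum_J\int_J\int|w^\kappa|^5dzdt\lesssim\kappa^{1/2}\int_ID(t)dt\le\kappa^{1/2}.
\end{equation}
We also claim that
\begin{equation}\label{eq:linf}
\sup_J\int_J\int_{\rr\ge r}|w^\kappa|^5dzdt\lesssim\kappa^{-1/2}(\kappa r)^{-3/4},\qquad0<r\le\kappa^{1/2}.
\end{equation}
By H\"older's inequality, the inner integral is $O(\kappa^{-1/2}\|w^\kappa\|_{L^6(\rr\ge r)}^{9/2})$. This settles the case $\kappa r\le4$. If $\kappa r>4$, the values of $w^\kappa$ on $\{\rr\ge r\}$ only involve those of $w$ on $\{\rr\ge r/2\}$. Moreover, Bernstein's inequality in $y$ and \eqref{eq:1D} give $\|P_{\le\la}w^\kappa\|_6\lesssim(\la/\kappa)^{2/3}$. As $\|P_{>\la}w\|_6\lesssim1$, \eqref{eq:smooth} yields
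\[
\int_J\|w^\kappa\|_{L^6(\rr\ge r)}^{9/2}dt\lesssim\Big(\frac\la\kappa\Big)^3+\frac1{\la^2}+\frac1{\la r}.
\]
The choice $\la=\kappa(\kappa r)^{-1/4}\ge r$ proves \eqref{eq:linf}.

\smallskip
\noindent{\bf Step 4: summation.} By \eqref{eq:l1} and \eqref{eq:linf}, for $q>1$ and $0<r\le\kappa^{1/2}$,
\[
\Big(\sum_J\Big(\int_J\int_{\rr\ge r}|w^\kappa|^5\Big)^{q'}\Big)^{1/q'}\lesssim\kappa^{\frac12-\frac1q}(\kappa r)^{-\frac3{4q}}.
\]
In the region $\rr\ge\kappa^{1/2}$, we take $q=4$ and use the first bound in \eqref{eq:ThetaJ}. The contribution to $\iint\Theta|w^\kappa|^5$ is $O(\eps\kappa^{-1/32})$. In the region $r\le\rr<2r$, where $r=2^{-i}\kappa^{1/2}$ and $i\ge1$, we take $q=5/2$ and use the second bound. The contribution is at most a constant times
\[
\eps r^{1/2}\kappa^{1/10}(\kappa r)^{-3/10}=\eps(r/\kappa)^{1/5}.
\]
These regions cover $\Omega$, outside of which $\Theta=0$. Thus $\iint\Theta|w^\kappa|^5\lesssim\eps\kappa^{-1/32}$, and the triangle inequality in $L^5(\Theta\,dzdt)$ gives \eqref{eq:goal}. The constants depend on $u$ only through $c_0$, which is invariant under the symmetries. This completes the proof of Proposition~\ref{prop:low}. \qed

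\subsection{The case $d\ge6$}

We now have $n\ge5$ dispersive directions, and we follow the strategy of \cite{KV}.

\begin{proposition}\label{prop:high}
Let $d\ge6$, and let $u$ be a critical solution with $N(t)\ge1$ on $\R$. There is $\gamma>0$ such that $\|P_{\le\la}u\|_{L^\infty(\R;L^2)}\lesssim\la^\gamma$. In particular, $u$ has finite mass.
\end{proposition}

\begin{proof}
Write $u_\la=P_\la u$, for $\la\in2^{\mathbb Z}$. By \eqref{eq:compact} and $N\ge1$, $\nabla_yu(t)$ is supported in a set $\{|y-y(t)|\le R\}$, up to an error in $L^2$ which is uniformly small for $R$ large. By \eqref{eq:disp} with $r=\infty$, $e^{itH}\nabla_yu(t)\rightharpoonup0$ in $L^2$ as $|t|\to\infty$. Hence, as weak limits in $L^2$,
\begin{equation}\label{eq:nowaste}
u_\la(t)=i\int_t^{+\infty}e^{-i(t-\tau)H}P_\la F(u)d\tau=-i\int_{-\infty}^te^{-i(t-\tau)H}P_\la F(u)d\tau .
\end{equation}
At frequency $\la$, Bernstein's inequality lets us replace $|t|^{-1}$ by $\min(\la^2,|t|^{-1})$ in \eqref{eq:disp}.

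\smallskip
\noindent{\bf Step 1: a small gain of decay.} Write $|f|_\varsigma=\|f\|_{L^\infty_t\cL^k}$, where $\frac nk=\frac{n-2}2-\varsigma$. Fix a small $s>0$, let $r$ be the exponent $k$ corresponding to $\varsigma=s$, and set
\[
a_\la=\la^{-s}|u_\la|_s,\qquad b_\la=\sup_\nu\min\Big(\frac\nu\la,\frac\la\nu\Big)^{s/2}a_\nu .
\]
By Bernstein's inequality and \eqref{eq:lowfreq}, both sequences are bounded and tend to zero as $\la\to0$. Interpolation with $|u_\la|_{-1}\lesssim\la^{-1}$ gives
\begin{equation}\label{eq:interp}
|u_\la|_\varsigma\lesssim\la^\varsigma a_\la^{\frac{1+\varsigma}{1+s}},\qquad-1\le\varsigma\le s .
\end{equation}
Let $u_\le=P_{\le\la}u$ and $u_>=P_{>\la}u$. Summing geometric series, we find
\begin{equation}\label{eq:env}
|u_\le|_s\lesssim\la^sb_\la,\qquad|u_>|_\varsigma+\la^{-1}|\nabla_yu_\le|_\varsigma\lesssim\la^\varsigma b_\la^{\frac{1+\varsigma}{1+s}}\quad\text{for }-\frac{3s}2\le\varsigma\le-\frac{2s}3 .
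\end{equation}
Since $n(\frac12-\frac1r)=1+s$, \eqref{eq:nowaste} gives $a_\la\lesssim\la^s\|P_\la F(u)\|_{L^\infty_t\cL^{r'}}$. Splitting $F(u)=F(u_\le)+(F(u)-F(u_\le))$, we infer
\[
a_\la\lesssim\la^s\big\||u_\le|^\al\big(\la^{-1}|\nabla_yu_\le|+|u_>|\big)+|u_>|^{1+\al}\big\|_{L^\infty_t\cL^{r'}}.
\]
If $\|\d_xf\|_{L^\infty_tL^2}\lesssim1$, then \eqref{eq:1D} and H\"older's inequality give
\[
\||f|^\al h\|_{L^\infty_t\cL^{r'}}\lesssim|f|_{\varsigma_1}^{\al/2}|h|_{\varsigma_2}\qquad\text{when }\frac\al2\varsigma_1+\varsigma_2=-s .
\]
For $f=u_\le$, we take $\varsigma_1=s$ and $\varsigma_2=-s(1+\frac\al2)$. For $f=u_>$, we take $\varsigma_1=\varsigma_2=-s/(1+\frac\al2)$. As $\al\le1$, \eqref{eq:env} applies. For $s$ small, we obtain $a_\la\lesssim b_\la^{1+\al/4}$.

Thus $a_\la\le b_\la/2$ for all small $\la$. Inserting this in the definition of $b_\la$, we get $b_\la\le\max(C\la^{s/2},b_\la/2)$, so $a_\la\lesssim\la^{s/2}$. By \eqref{eq:interp}, $|u|_\varsigma<\infty$ for all $\varsigma<0$ close to $0$. With \eqref{eq:1D}, this means that for all small $\delta>0$,
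\begin{equation}\label{eq:subcrit}
|u|^\al\in L^\infty_tL^{n/(2+\delta)}_yL^\infty_x .
\end{equation}

\smallskip
\noindent{\bf Step 2: double Duhamel argument.} Fix such a $\delta<1/2$, with $1/\delta$ not an integer. Define $k$ by $\frac1{k'}=\frac12+\frac{2+\delta}n$; then $k'>1$ since $n\ge5$. Suppose that
\begin{equation}\label{eq:ind}
\|\delta_hu\|_{L^\infty_tL^2}\lesssim|h|^\theta\qquad\text{for all }h,
\end{equation}
with $0<\theta\le1$. This holds for $\theta=1$. By \eqref{eq:subcrit}, $\|\delta_hF(u)\|_{\cL^{k'}}\lesssim|h|^\theta$, and so $\|P_\la F(u)\|_{\cL^{k'}}\lesssim\la^{-\theta}$. Taking the scalar product of the two expressions in \eqref{eq:nowaste}, we get
\[
\|u_\la(t)\|_2^2\lesssim\la^{-2\theta}\int_0^\infty\!\!\int_0^\infty\min\Big(\la^2,\frac1{\tau+\tau'}\Big)^{2+\delta}d\tau d\tau'\lesssim\la^{2(\delta-\theta)}.
\]
If $\theta>\delta$, summation over $\la$ gives \eqref{eq:ind} with $\theta-\delta$ in place of $\theta$. After finitely many steps $\theta<\delta$, and the proposition follows with $\gamma=\delta-\theta$.
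\end{proof}

\subsection{End of the argument}

By Lemma~\ref{lem:crit}, there is a critical solution $u$ with $N(t)\ge1$ on $\R$.

Suppose first that $N(t_k)\to\infty$ for some times $t_k$. If $d\ge6$, conservation of mass, Proposition~\ref{prop:high} and \eqref{eq:lowfreq} give
\[
\|u(0)\|_2\le C\la^\gamma+\lim_{k\to\infty}\|P_{>\la}u(t_k)\|_2=C\la^\gamma
\]
for every $\la$, so $u=0$. If $d\le5$, \eqref{eq:lowfreq} shows that Proposition~\ref{prop:low} applies to $u(t_k+\cdot)$, with $\eps=\eps_k\to0$. Thus $u(0)=v_k+w_k$, where $v_k\to0$ in $\dZ$ and $w_k\to0$ in $L^2$. Again $u=0$, which is absurd.

So $N$ is bounded from above and from below. By \eqref{eq:compact}, the orbit of $u$ is relatively compact in $\dot H^1$ up to translations, and $\|\nabla u(t)\|_2\ge\delta_0>0$. Both properties are preserved by rescaling. We claim that, after a rescaling, we can write $u=v+w$ with
\[
\sup_{t\in\R}\|\nabla v(t)\|_2\le\frac{\delta_0}2,\qquad\int_\R D(t)dt<\infty .
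\]
If $d\ge6$, this holds with $v=0$, by Propositions~\ref{prop:high} and~\ref{prop:mor}. If $d\le5$, we rescale so that $N(0)$ is large, and use \eqref{eq:lowfreq} and Proposition~\ref{prop:low}.

Choose times $t_k$ with $D(t_k)\to0$. After extraction, there are points $z_k=(x_k,y_k)$ such that $u(t_k,z_k+\cdot)\to f$ in $\dot H^1$. The nonnegative functions $\rho(t_k,y_k+\cdot)$ tend to zero as distributions, so $w(t_k,z_k+\cdot)\to0$ in $L^2_{\rm loc}$. Therefore $v(t_k,z_k+\cdot)\rightharpoonup f$, and
\[
\delta_0\le\|\nabla f\|_2\le\frac{\delta_0}2 .
\]
This contradiction proves Theorem~\ref{theo:main}, and with it Theorems~\ref{theo:cauchy}, \ref{theo:wave} and~\ref{theo:AC}. \qed

\begin{thebibliography}{99}

\bibitem{ACS} P.~Antonelli, R.~Carles and J.~Drumond Silva, \emph{Scattering for nonlinear Schr\"odinger equation under partial harmonic confinement}, Comm. Math. Phys. 334 (2015), 367--396.

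\bibitem{BG} H.~Bahouri and P.~G\'erard, \emph{High frequency approximation of solutions to critical nonlinear wave equations}, Amer. J. Math. 121 (1999), 131--175.

\bibitem{Bo} J.~Bourgain, \emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc. 12 (1999), 145--171.

\bibitem{BGT} N.~Burq, P.~G\'erard and N.~Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004), 569--605.

\bibitem{CG} R.~Carles and C.~Gallo, \emph{Scattering for the nonlinear Schr\"odinger equation with a general one-dimensional confinement}, J. Math. Phys. 56 (2015), 101503; arXiv:1502.00994.

\bibitem{CCT} M.~Christ, J.~Colliander and T.~Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.

\bibitem{CK} M.~Christ and A.~Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.

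\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008), 767--865.

\bibitem{DM} G.~Dal Maso and U.~Mosco, \emph{Wiener's criterion and $\Gamma$-convergence}, Appl. Math. Optim. 15 (1987), 15--63.

\bibitem{Jao1} C.~Jao, \emph{The energy-critical quantum harmonic oscillator}, Comm. Partial Differential Equations 41 (2016), 79--133.

\bibitem{Jao2} C.~Jao, \emph{Energy-critical NLS with potentials of quadratic growth}, arXiv:1411.4950.

\bibitem{KT} M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem{KM} C.~Kenig and F.~Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006), 645--675.

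\bibitem{KV} R.~Killip and M.~Visan, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. 132 (2010), 361--424.

\bibitem{KVZ} R.~Killip, M.~Visan and X.~Zhang, \emph{Energy-critical NLS with quadratic potentials}, Comm. Partial Differential Equations 34 (2009), 1531--1565.

\bibitem{Kw} B.~Kwak, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equations on $\mathbb T^d$}, preprint, 2024.

\bibitem{Luo} Y.~Luo, \emph{Critical scattering for the nonlinear Schr\"odinger equation on waveguide manifolds}, arXiv:2506.00442.

\bibitem{MSZZZ} Z.~Ma, Y.~Song, R.~Zhang, Z.~Zhao and J.~Zheng, \emph{On scattering for two-dimensional quintic Schr\"odinger equation under partial harmonic confinement}, arXiv:2409.09789.

\bibitem{PV} F.~Planchon and L.~Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.

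\bibitem{RV} E.~Ryckman and M.~Visan, \emph{Global well-posedness and scattering for the defocusing energy-critical nonlinear Schr\"odinger equation in $\R^{1+4}$}, Amer. J. Math. 129 (2007), 1--60.

\bibitem{Sh} Z.~Shen, \emph{$L^p$ estimates for Schr\"odinger operators with certain potentials}, Ann. Inst. Fourier 45 (1995), 513--546.

\bibitem{TV12} N.~Tzvetkov and N.~Visciglia, \emph{Small data scattering for the nonlinear Schr\"odinger equation on product spaces}, Comm. Partial Differential Equations 37 (2012), 125--135.

\bibitem{TV16} N.~Tzvetkov and N.~Visciglia, \emph{Well-posedness and scattering for nonlinear Schr\"odinger equations on $\R^d\times\mathbb T$ in the energy space}, Rev. Mat. Iberoam. 32 (2016), 1163--1188.

\bibitem{Vi} M.~Visan, \emph{The defocusing energy-critical nonlinear Schr\"odinger equation in higher dimensions}, Duke Math. J. 138 (2007), 281--374.

\bibitem{Zh} Z.~Zhao, \emph{On scattering for the defocusing nonlinear Schr\"odinger equation on waveguide $\R^m\times\mathbb T$ (when $m=2,3$)}, arXiv:1712.01266.

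\end{thebibliography}

\end{document}
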